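\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\rea}{Re}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{tr}

\title[Blow-up for NLS with point interaction]{Finite time blow-up in the energy space for the 2D NLS with point interaction: all supercritical powers, no symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing planar nonlinear Schr\"odinger equation with a point interaction and an arbitrary power $p>3$. We prove that an energy solution whose Pohozaev functional stays below a negative constant blows up in finite time. Neither symmetry nor finite variance is assumed. This removes radiality and the restriction $p\le5$ from a theorem of Forcella and Georgiev, and yields a dichotomy that also covers negative energies. The free Laplacian is included; there the result was known for $p\le5$. For $p>5$ the proof uses a virial weight built from the solution, one length scale at a time.
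\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the focusing Cauchy problem
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu=\Delta_\alpha u-|u|^{p-1}u,\\
u(0,x)=u_0(x),
\end{cases}
\qquad x\in\R^2,\quad p>3.
\end{equation}
We keep the notation of Forcella and Georgiev \cite{FG}. For $\alpha\in\R$, the operator $\Delta_\alpha$ is the self-adjoint extension of $-\Delta|_{C_c^\infty(\R^2\setminus\{0\})}$ with negative eigenvalue $e_\alpha=-4e^{-4\pi\alpha-2\gamma}$, where $\gamma$ is Euler's constant. Its quadratic form $F$ is defined on the energy space $H^1_\alpha$. This space consists of the functions $u=\phi^\lambda+q\mathbb G^\lambda$ with $\phi^\lambda\in H^1$, $q\in\mathbb C$ and $\mathbb G^\lambda=(\lambda-\Delta)^{-1}\delta$. We also allow $\alpha=\infty$, meaning $\Delta_\infty=-\Delta$, $H^1_\infty=H^1$, $q=0$ and $e_\infty=0$.

By \cite{FGI,FG} (and \cite{Caz} if $\alpha=\infty$), each $u_0\in H^1_\alpha$ generates a unique maximal solution $u\in C((-T_{\min},T_{\max});H^1_\alpha)$, whose norm diverges at any finite endpoint. The mass and the energy
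\[
M(u)=\|u\|_{L^2}^2,\qquad E(u)=\frac12F(u)-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}
\]
are conserved. The Pohozaev functional is
\[
P(u)=F(u)-\frac{p-1}{p+1}\|u\|_{L^{p+1}}^{p+1}+\frac{|q|^2}{4\pi}.
\]
Our first result is Glassey's criterion \cite{Gl} on the whole energy space.

\begin{theorem}\label{thm-crit}
Let $\alpha\in\R\cup\{\infty\}$, $p>3$ and $u_0\in H^1_\alpha$. If
\[
\sup_{0\le t<T_{\max}}P(u(t))<0,
\]
then $T_{\max}<\infty$. The same holds for negative times.
\end{theorem}

To turn this into conditions on the datum, let $S_\omega=E+\frac\omega2M$ be the action and $v_\omega$ a ground state, for $\omega>|e_\alpha|$.

\begin{theorem}\label{thm-data}
Let $\alpha\in\R\cup\{\infty\}$, $p>3$ and $u_0\in H^1_\alpha$.\smallskip

\noindent\textit{(i)} Suppose that $\max\{E(u_0),0\}+\frac\omega2M(u_0)<S_\omega(v_\omega)$ for some $\omega>|e_\alpha|$. If
\[
P(u_0)<\min\{2E(u_0),0\},
\]
then $T_{\min}$ and $T_{\max}$ are finite. Otherwise the solution is global and bounded in $H^1_\alpha$.\smallskip

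\noindent\textit{(ii)} Whatever the mass, $T_{\min}$ and $T_{\max}$ are finite if
\[
E(u_0)<-\frac{p-3}{2(p-1)}\,e^{\frac2{p-3}}\,|e_\alpha|\,M(u_0).
\]
\end{theorem}

When $E(u_0)\ge0$, the blow-up conditions in \textit{(i)} read $S_\omega(u_0)<S_\omega(v_\omega)$ and $P(u_0)<0$. Under these conditions, blow-up was proved by Finco and Noja \cite{FN} for data of finite variance, and in \cite[Theorem 1.2]{FG} for radial data and $3<p\le5$. Theorem \ref{thm-data} contains both results.

For the free Laplacian, the restriction $p\le5$ goes back to the radial theorem of Ogawa and Tsutsumi \cite{OT}. For general data it was long known only that the solution either blows up in finite time or is unbounded in infinite time; see Holmer and Roudenko \cite{HR} and Du, Wu and Zhang \cite{DWZ}. Very recently Yang \cite{Y} excluded the second alternative for the 3D cubic equation. B.~Liu and Yang \cite{LY} then did so for critical Sobolev indices $0<s_c\le\frac12$, which in the plane means $3<p\le5$; see \cite[Remark 3.3]{LY} for the reason why their argument stops there. The mass-critical free equation was treated by X.~Liu \cite{L}. To our knowledge, for $p>5$ the blow-up statements above are new even when $\alpha=\infty$, where \textit{(ii)} covers all data of negative energy.

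The proof goes through an a priori bound that needs no assumption on the datum.

\begin{theorem}\label{thm-av}
Let $\alpha\in\R\cup\{\infty\}$, $p>3$ and $u_0\in H^1_\alpha$. If $T_{\max}=\infty$, then
\[
\sup_{t\ge1}\int_t^{t+1}\|u(t')\|_{H^1_\alpha}^2\,dt'\le C(\alpha,p,M(u_0),E(u_0)).
\]
\end{theorem}

We replace the field $x$ in the virial identity by a bounded field $X$ that depends on the solution. It must equal $x$ near the defect, satisfy $\nabla X\le\Id$ up to a small error, and have large divergence where the potential energy is concentrated. There are two constructions.\smallskip

\noindent\textup{(i)} For $p\le5$ we obtain $\di X\approx2$ on the concentration set by the projection and averaging method of \cite{Y,LY}, adapted to the defect.\smallskip

\noindent\textup{(ii)} For $p>5$ the concentration set may be a very long filament, and divergence $2$ is out of reach. However, divergence $1$ is then enough when the norm is large. We obtain it by adding the gradients of smoothed logarithms of the density over many scales. The smoothing is anisotropic, and its shape at each scale is dictated by the Hessian accumulated at coarser scales. This feedback keeps the total Hessian almost nonnegative, with trace at most $1$. It is the main new idea of the paper.\smallskip

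The value $1$, and the use of a determinant to steer the feedback, were suggested by the theory of divergence-free tensors \cite{DR,Se}. No result of that theory is used.

\section{Preliminary tools}

\subsection{The singular Laplacian}
We recall some facts from \cite{AGKH,FG}. For $\alpha\in\R$ and $\lambda>|e_\alpha|$,
\[
F(u)=\|\nabla\phi^\lambda\|_{L^2}^2+\lambda\big(\|\phi^\lambda\|_{L^2}^2-\|u\|_{L^2}^2\big)+\frac{|q|^2}{4\pi}\log\frac\lambda{|e_\alpha|},
\]
and neither $q$ nor $F(u)$ depends on $\lambda$. If $u\in\mathcal D(\Delta_\alpha)$, then $\phi^\lambda\in H^2$ and $\Delta_\alpha u=-\Delta u$ for $x\ne0$. Near the origin, $\nabla\mathbb G^\lambda=-x/(2\pi|x|^2)+O(1)$. With $\|u\|_{H^1_\alpha}^2=F(u)+(1+|e_\alpha|)M(u)$ we therefore have
\begin{equation}\label{emb}
\|u\|_{L^r}+\|\min\{|x|,1\}\nabla u\|_{L^2}\le C_r\|u\|_{H^1_\alpha},\qquad2\le r<\infty.
\end{equation}
The choice $\lambda=e^\beta|e_\alpha|$ gives
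\begin{equation}\label{charge}
\beta\frac{|q|^2}{4\pi}\le F(u)+e^\beta|e_\alpha|M(u),\qquad\beta>0.
\end{equation}
Both estimates also hold for $\alpha=\infty$.

Until Section \ref{sec-blow}, $u$ is a solution on a compact interval $I$, and
\[
\rho=|u|^2,\quad j=2\ima(\bar u\nabla u),\quad\N(t)=\big(1+\|u(t)\|_{H^1_\alpha}^2\big)^{1/2},\quad c_p=\frac{2(p-1)}{p+1}.
\]
The constants $c,C>0$, and those implicit in $\lesssim$, may depend on $\alpha,p,M,E$. The constants $C_\eps$ may also depend on $\eps$. \emph{None of them depends on $I$.} From the identities
\begin{equation}\label{PE}
P=(p-1)E-\frac{p-3}2F+\frac{|q|^2}{4\pi},\qquad c_p\|u\|_{L^{p+1}}^{p+1}=(p-1)(F-2E),
\end{equation}
and \eqref{charge} with $\beta$ large, we get $\|u\|_{L^{p+1}}^{p+1}\lesssim\N^2$ and
\begin{align}
P(u)&\le C-c\N^2&&\text{if }p>3,\label{coer3}\\
4P(u)+c_p\|u\|_{L^{p+1}}^{p+1}&\le C-c\N^2&&\text{if }p>5.\label{coer5}
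\end{align}

\subsection{Virial identities}
Away from the origin $u$ solves the free equation, so
\begin{equation}\label{cont}
\frac d{dt}\int a\rho\,dx=\int\nabla a\cdot j\,dx
\end{equation}
for every $a\in C_b^2$ that vanishes near $0$. By \eqref{emb} and approximation, \eqref{cont} also holds if $a=|x|^2/2$ near $0$.

The next lemma extends the identities of \cite{FN,FG} to general fields. We write $D^+$ for the upper right Dini derivative. Recall that an inequality $D^+f\le g$ between continuous functions $f,g$ can be integrated.

\begin{lemma}\label{lem-vir}
Let $X\in C(I;C_b^2(\R^2;\R^2))$ satisfy $X(t,x)=x$ for $|x|\le1$. Then $\M_X(t)=\int X\cdot j\,dx$ is continuous, $|\M_X|\lesssim\|X\|_{L^\infty}\N$, and
\[
D^+\M_X=4P(u)+\mathcal R_1+\mathcal R_2+\mathcal R_3+\mathcal R_4,
\]
where
\begin{align*}
\mathcal R_1&=-4\rea\int(\Id-\nabla X)\nabla u\cdot\nabla\bar u\,dx,&\mathcal R_2&=c_p\int(2-\di X)|u|^{p+1}dx,\\
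\mathcal R_3&=\int\nabla\di X\cdot\nabla\rho\,dx,&\mathcal R_4&=\limsup_{t'\downarrow t}\int\frac{X(t')-X(t)}{t'-t}\cdot j(t)\,dx.
\end{align*}
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{emb}. Since $\mathcal R_1,\mathcal R_2,\mathcal R_3$ are continuous in $(X,u)\in C_b^2\times H^1_\alpha$, it suffices to prove the identity for $X$ independent of $t$.

The operator $Av=2X\cdot\nabla v+(\di X)v$ is skew-symmetric and bounded from $H^1_\alpha$ to $L^2$, and $\M_X=\ima\int\bar uAu$. Let $v\in\mathcal D(\Delta_\alpha)$ and $r<1$. Integration by parts gives
\[
2\rea\int_{|x|>r}(-\Delta\bar v)(Av-2v)\,dx=\mathcal R_1(v)+\mathcal R_3(v)+r\int_{|x|=r}\big(4|\partial_rv|^2-2|\nabla v|^2\big).
\]
Along some sequence $r\to0$ we have $r\int_{|x|=r}|\nabla\phi^\lambda|^2\to0$, while $r\int_{|x|=r}|\nabla\mathbb G^\lambda|^2\to\frac1{2\pi}$. The boundary term thus tends to $|q|^2/\pi$, and
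\begin{equation}\label{poho}
2\rea\int\overline{\Delta_\alpha v}\,Av\,dx=4F(v)+\frac{|q|^2}\pi+\mathcal R_1(v)+\mathcal R_3(v).
\end{equation}
Let $\Pi_k=\mathbf 1_{(-\infty,k]}(\Delta_\alpha)$ and $f=|u|^{p-1}u\in C(I;L^2)$. Then $u_k=\Pi_ku$ belongs to $C^1(I;\mathcal D(\Delta_\alpha))$, and
\[
\frac d{dt}\ima\int\bar u_kAu_k\,dx=2\rea\int\overline{(\Delta_\alpha u_k-\Pi_kf)}\,Au_k\,dx.
\]
Insert \eqref{poho} and let $k\to\infty$; here $u_k\to u$ in $C(I;H^1_\alpha)$ and $\Pi_kf\to f$ in $C(I;L^2)$. Since $2\rea\int\bar fAu=c_p\int\di X\,|u|^{p+1}$, the identity follows.
\end{proof}

\subsection{The concentration set}
Fix a smooth radial function $0\le\eta\le1$ with $\eta=0$ for $|x|\le1$ and $\eta=1$ for $|x|\ge2$. Put $w=\eta u\in H^1$. Given $0<\delta\le1$ and $0<U_0<U_1$, let $r(x)=\delta|w(x)|^{-(p-1)/2}$ and
\[
\Omega(t)=\Big\{x:\ U_0\le|w(x)|\le U_1,\quad\int_{B(x,r(x))}|w|^2\ge\tfrac12r(x)^2|w(x)|^2\Big\}.
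\]
We denote the uncentered Hardy--Littlewood maximal operator by $\mathsf M$.

\begin{lemma}\label{lem-conc}
Given $\delta$, $U_0$ and $I$, there is $U_1$ such that for all $t\in I$ and $R\ge2$,
\[
\int_{\{|x|>R\}\setminus\Omega(t)}|u|^{p+1}dx\le C\delta^2\N^2+U_0^{p-1}\int_{|x|>R}|u|^2dx.
\]
\end{lemma}

\begin{proof}
The set $\{|w|<U_0\}$ gives the last term. The set $\{|w|>U_1\}$ contributes at most $U_1^{-1}\sup_I\|u\|_{L^{p+2}}^{p+2}$, which is below $\delta^2$ for large $U_1$. At any other point outside $\Omega(t)$, the mean of $|w|$ on $B(x,r(x))$ is at most $|w(x)|/2$. For a.e.\ $x$ this mean differs from $|w(x)|$ by at most
\[
C\int_{B(x,r(x))}\frac{|\nabla w(y)|}{|x-y|}\,dy\le Cr(x)\,\mathsf M(\nabla w)(x),
\]
as in Hedberg \cite{He}. Hence $|w|^{(p+1)/2}\le C\delta\,\mathsf M(\nabla w)$ at these points. We square and integrate.
\end{proof}

Only $U_1$ depends on $I$, and all our bounds will be uniform in $U_1$.

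\subsection{Ground states}
For $\omega>|e_\alpha|$ a ground state exists and satisfies
\begin{equation}\label{nehari}
0<S_\omega(v_\omega)=\inf\big\{S_\omega(v):\ v\ne0,\ F(v)+\omega M(v)=\|v\|_{L^{p+1}}^{p+1}\big\};
\end{equation}
see \cite{FGI}, and \cite{Caz} for $\alpha=\infty$. The following is a version of the scaling argument of \cite{FN} that allows negative energy.

\begin{lemma}\label{lem-var}
If $0\ne v\in H^1_\alpha$ and $P(v)\le\min\{2E(v),0\}$, then $P(v)\le2(S_\omega(v)-S_\omega(v_\omega))$.
\end{lemma}

\begin{proof}
Let $v_z(x)=\sqrt z\,v(\sqrt z\,x)$, $a=\frac{p-1}2>1$ and $N=\frac1{p+1}\|v\|_{L^{p+1}}^{p+1}$. Then $F(v_z)=zF(v)+\frac{|q|^2}{4\pi}z\log z$, and so
\[
S_\omega(v_z)-S_\omega(v)-\frac{z-1}2P(v)=\frac{|q|^2}{8\pi}(z\log z-z+1)-N\big(z^a-1-a(z-1)\big).
\]
The hypothesis $P\le2E$ means $\frac{|q|^2}{8\pi}\le(a-1)N$. The right-hand side is therefore at most $Nz\big(1+(a-1)\log z-z^{a-1}\big)\le0$. As $P(v)\le0$, we get $S_\omega(v_z)\le S_\omega(v)-\frac12P(v)$ for all $z>0$.

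The quantity $F(v_z)+\omega M(v_z)-\|v_z\|_{L^{p+1}}^{p+1}$ is positive for small $z$ and negative for large $z$. Hence some $v_z$ is admissible in \eqref{nehari}, which proves the claim.
\end{proof}

\section{Virial weights for $3<p\le5$}

The triangular maximal function, the slope-constrained projection and the logarithmic average used in this section are due to \cite{Y,LY}, as are their main properties. We add a symmetrization and an artificial mass at the origin, which force $X=x$ near the defect, and we give the whole argument.

\begin{prop}\label{prop-low}
Let $3<p\le5$ and $0<\eps<\frac14$. There is a field $X$ as in Lemma \ref{lem-vir} such that
\[
|\M_X|\le C_\eps\N,\qquad D^+\M_X\le4P(u)+C\eps\N^2.
\]
\end{prop}

\begin{proof}
Take $U_0=\eps$, $\delta=\eps^{(p-1)/2}$, and $U_1$ from Lemma \ref{lem-conc}. On $\Omega(t)$ we have $r_0\le r(x)\le1$, where $r_0=\delta U_1^{-(p-1)/2}$. Let $\xi$ be a smooth even probability density supported in $[-r_0,r_0]$. The field will be $X=(X_1(t,x_1),X_2(t,x_2))$. We construct $X_1$; the construction of $X_2$ is the same.\smallskip

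\noindent\emph{Step 1: the density.} Let $n(t,y)$ be the even part of $\int\rho(t,y,x_2)\,dx_2$, and let $J(t,y)$ be the odd part of $\int j_1(t,y,x_2)\,dx_2$. Fix a real even $b\in C_c^\infty(-2,2)$ with $\int b^2=1$, write $\eta(y)=\eta(y,0)$, and set
\[
m=\xi*\Big(\eta^2n+\Big(64+\int(1-\eta^2)n\Big)b^2\Big),\qquad\Phi(t,y)=\int_0^ym.
\]
The function $m$ is smooth and even, has constant integral $64+M$, and equals $\xi*n$ for $|y|\ge3$. By \eqref{cont}, and by the convexity and homogeneity of $f\mapsto\int|(\sqrt f)'|^2$,
\begin{equation}\label{m}
\partial_t\Phi=-\xi*J\ \text{ for }|y|\ge3,\qquad\|(\sqrt m)'\|_{L^2}\lesssim\N.
\end{equation}
Define
\[
m^*(y)=\sup_{\pm,\ r>0}\frac2{r^2}\int_0^r(r-z)\,m(y\pm z)\,dz.
\]
This function is positive and Lipschitz, tends to $0$ at infinity, and satisfies $m\le m^*$. The mean $\bar m$ of $m$ between $y$ and $y\pm r$ is at most $2m^*(y)$. Hence
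\begin{equation}\label{mlow}
m^*(y)\ge\frac1{4r}\int_{y-r}^{y+r}m,
\end{equation}
and the choice $r=8$ gives $m^*\ge2$ on $[-5,5]$.

Each average in the definition of $m^*$ has $y$-derivative $\pm\frac2r(\bar m-m(y))$. Moreover $|\sqrt{\bar m}-\sqrt{m(y)}|\le r\,\mathsf M((\sqrt m)')(y)$. It follows that
\begin{equation}\label{mstar}
|(m^*)'|\le C\sqrt{m^*}\;\mathsf M((\sqrt m)')\quad\text{a.e.}
\end{equation}

\noindent\emph{Step 2: the field.} For $N\ge1$ let $B_N=y^2/2-N\int_0^y\Phi$, and let $\check B_N$ be its convex envelope. Put $D_N=B_N-\check B_N\ge0$ and $g_N=y-\check B_N'=N\Phi+D_N'$.

By Taylor's formula, the tangent to $B_N$ at $y$ lies below the graph if and only if $Nm^*(y)\le1$. Thus $\{D_N>0\}$ is the bounded open set $\{Nm^*>1\}$. On each of its components, $\check B_N$ is affine and tangent to $B_N$ at both ends. Therefore $g_N$ is odd and Lipschitz, and
\[
g_N'=1\ \text{ on }\{Nm^*>1\},\qquad g_N'=Nm\le1\ \text{ a.e.\ elsewhere}.
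\]
In particular $g_N(y)=y$ on $[-5,5]$, and $|g_N|\le N(64+M)$. Set
\[
\Lambda=\eps^{-1}\log(48\eps^{-2}),\qquad g=\frac1\Lambda\int_1^{e^\Lambda}g_N\frac{dN}N,\qquad X_1=\xi*g.
\]
Then $|X_1|\le C_\eps$, $0\le X_1'\le1$, and $X_1(y)=y$ on $[-4,4]$. Hence $\mathcal R_1\le0$. With $\nu=\min\{e^\Lambda,\max\{1,1/m^*\}\}$ we have
\begin{equation}\label{gprime}
\Lambda g'=\Lambda-\log\nu+m(\nu-1).
\end{equation}

\noindent\emph{Step 3: the term $\mathcal R_2$.} Let $x\in\Omega(t)$ with $|x_1|>4$, and write $U=|w(x)|$, $r=r(x)$. If $|y-x_1|\le r_0$, then $\int_{y-3r}^{y+3r}m\ge r^2U^2/4$. By \eqref{mlow}, and because $p\le5$,
\[
48\,m^*(y)\ge rU^2=\delta U^{(5-p)/2}\ge\eps^2.
\]
So \eqref{gprime} gives $X_1'(x_1)\ge1-\eps$, a bound that is trivial for $|x_1|\le4$. Thus $2-\di X$ vanishes for $|x|\le4$, is at most $2\eps$ on $\Omega(t)$, and is at most $2$ everywhere. Lemma \ref{lem-conc} yields $\mathcal R_2\le C\eps\N^2$.\smallskip

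\noindent\emph{Step 4: the term $\mathcal R_3$.} By \eqref{gprime}, $\Lambda g''=-(1-m\nu)\nu'/\nu+m'(\nu-1)$. Hence $\Lambda|g''|\le(|(m^*)'|+|m'|)/m^*$. The function $g''$ is odd and vanishes on $[-5,5]$, so \eqref{m} and \eqref{mstar} give
\[
\int X_1''\,\partial_1\rho\,dx=\int g''m'\,dy\lesssim\Lambda^{-1}\|(\sqrt m)'\|_{L^2}^2\lesssim\eps\N^2.
\]

\noindent\emph{Step 5: the term $\mathcal R_4$.} Let $[\,\cdot\,]$ denote the increment between times $t$ and $t'>t$. At each time $g_N'\le1$, with equality where $D_N>0$. Hence $[g_N]'[D_N]\ge0$, and
\[
N\int[g_N][\Phi]=\|[g_N]\|_{L^2}^2+\int[g_N]'[D_N]\ge\|[g_N]\|_{L^2}^2.
\]
Now $[g_N]$ is supported in $\{|y|\ge5\}$. In $L^2$ of that set, $[\Phi]=-(t'-t)(\xi*J(t)+o(1))$ by \eqref{m}. Therefore, uniformly in $N\le e^\Lambda$,
\[
\|[g_N]\|_{L^2}=O(t'-t),\qquad\int[g_N]\,\xi*J(t)\le o(t'-t).
\]
The first bound shows that $X\in C(I;C_b^2)$. Since $\int[X_1]j_1(t)\,dx=\int[g]\,\xi*J(t)\,dy$, the second gives $\mathcal R_4\le0$. Lemma \ref{lem-vir} concludes the proof.
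\end{proof}

\section{Virial weights for $p>5$}

Fix $0<\eps<\frac14$. Choose a radial $\chi\in C_c^\infty(\R^2;[0,1])$ with $\chi=1$ on the unit ball and $|x||\nabla\chi|\le\eps$, and put $\chi_R=\chi(\cdot/R)$. This section is devoted to the following statement.

\begin{prop}\label{prop-high}
For every $R\ge C_\eps$ there is a field $X$ as in Lemma \ref{lem-vir} such that
\begin{gather*}
\Big|\M_X-\int\chi_R\,x\cdot j\,dx\Big|\le C\N,\\
D^+\M_X\le4P(u)+c_p\int_{|x|>R}|u|^{p+1}dx+C\eps\N^2+C_\eps\int_{|x|>R}|u|^2dx.
\end{gather*}
\end{prop}

In this section the constants implicit in $\lesssim$ and $\simeq$ may also depend on $\eps$ and on the order of differentiation. They never depend on the parameters $s,\tau_0,\tau_1$ introduced below.

\subsection{Estimates at one scale}
Put $\sigma=1+|w|^2$, $J=\eta^2j$, $f=\nabla(\eta^2)\cdot j$ and $D=(|u|+|\nabla u|)\mathbf 1_{\{|x|\ge1\}}$. By \eqref{cont} and \eqref{emb},
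\begin{equation}\label{sigma}
\partial_t\sigma+\di J=f,\qquad|\nabla\sigma|+|J|+|f|\lesssim\sqrt\sigma\,D,\qquad\|D\|_{L^2}\lesssim\N.
\end{equation}
Let $b=\frac1{2(p-1)}$, and fix an integer $n\ge2$ with $\frac2{n-1}\le\frac b4$. Let $\mathcal S$ be the convex set of symmetric matrices $\Sigma$ with $\Id\le\Sigma\le(1+3\eps^{-2})\Id$. For $0<s\le1$ and $\Sigma\in\mathcal S$, consider the probability density
\[
\varphi=\varphi_{s,\Sigma}=n\int_1^\infty G_{\nu s\Sigma}\,\nu^{-n-1}d\nu,\qquad G_\Sigma(x)=\frac{e^{-x\cdot\Sigma^{-1}x/4}}{4\pi\sqrt{\det\Sigma}}.
\]
It almost solves a heat equation in $s$, but it has polynomial tails. Indeed, $\varphi$ is obtained from $\varphi_{1,\Id}$ by a linear change of variables, and $\int_1^\infty e^{-|x|^2/\nu}\nu^{-a-1}d\nu\simeq(1+|x|^2)^{-a}$ for $a>0$. So, with $K_s(x)=s^{-1}(1+|x|^2/s)^{-n-1}$,
\begin{equation}\label{ker}
\varphi\simeq K_s,\qquad|\nabla^k\partial_\Sigma^l\varphi|\lesssim(\sqrt s+|x|)^{-k}K_s.
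\end{equation}
We define three functions of $(s,\Sigma,t,x)$:
\[
\mu=\varphi*\sigma,\qquad\ell=\log\mu,\qquad h=\varphi*\ell.
\]
Their derivatives are always partial derivatives in these four variables, even when we later evaluate them at a matrix $\Sigma$ that depends on $(t,x)$. We write $\Sigma:H=\tr(\Sigma H)$.

\begin{lemma}\label{lem-one}
The following estimates hold.\smallskip

\noindent\textit{(i)} $|h-\ell|\lesssim1$, and $|\nabla^k\partial_\Sigma^lh|\lesssim s^{-k/2}$ if $k+l\ge1$.\smallskip

\noindent\textit{(ii)} $-2s\,\Sigma:\nabla^2h\ge-s\partial_sh-b/4$.\smallskip

\noindent\textit{(iii)} There are functions $V_s,\tilde V_s$ of $(t,x)$, independent of $\Sigma$, such that for $k,l\ge0$
\begin{gather*}
|\nabla^{k+1}\partial_\Sigma^lh|+\sqrt s\,|\partial_t\nabla^k\partial_\Sigma^lh|\lesssim s^{-k/2}V_s,\qquad s|\nabla\Delta h|\lesssim\tilde V_s,\\
\int\sigma V_s^2\,dx\lesssim\N^2,\qquad\int_0^1\!\!\int\sigma\tilde V_s^2\,dx\,\frac{ds}s\lesssim\N^2.
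\end{gather*}

\noindent\textit{(iv)} If $\theta:\R^2\to[0,1]$ and $\Sigma:\R^2\to\mathcal S$ have Lipschitz constants $\lesssim\kappa/\sqrt s$, then
\[
-2s\int\theta(x)\,J(x)\cdot(\partial_t\nabla h)(s,\Sigma(x),t,x)\,dx\lesssim(\kappa+s)\N^2.
\]
\end{lemma}

\begin{proof}
\textit{(i)} By \eqref{ker}, $|\nabla^k\partial_\Sigma^l\ell|\lesssim s^{-k/2}$ for $k+l\ge1$. Differentiate $h=\varphi*\ell$, putting all $x$-derivatives on $\ell$. The only terms in which $\ell$ is not differentiated are $(\partial_\Sigma^l\varphi)*\ell$ with $l\ge1$. These, and $h-\ell$, are bounded because $\int\partial^l_\Sigma\varphi=0$, $\int\varphi=1$, $|\nabla\ell|\lesssim s^{-1/2}$ and $\int|x|K_s\lesssim\sqrt s$.\smallskip

\noindent\textit{(ii)} Let $L=s\Sigma:\nabla^2$ and $Q=s\partial_s\varphi-L\varphi$. Write $G=G_{\nu s\Sigma}$, so that $\partial_\nu G=LG$ and $s\partial_sG=\nu LG$. Then
\[
Q=L\Big(n\int_1^\infty(\nu-1)G\,\nu^{-n-1}d\nu\Big)=n\int_1^\infty\Big(n-\frac{n+1}\nu\Big)G\,\nu^{-n-1}d\nu,
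\]
where the second formula follows by integrating by parts in $\nu$.

For $\nu\ge1$, the function $e^{x\cdot\Sigma^{-1}x/4s}G(x-y)$ is log-convex in $x$. Hence so is $e^{x\cdot\Sigma^{-1}x/4s}\mu$, and $L\ell\ge-1$. The kernel in parentheses in the first formula is nonnegative with integral $\frac1{n-1}$. Therefore $Q*\ell\ge-\frac1{n-1}$.

Next, consider the mean of $1/\nu$ for the measure $G(x)\nu^{-n-1}d\nu$ on $[1,\infty)$. At $x=0$ it equals $\frac{n+1}{n+2}$. It is no larger at other points, because the exponential factor in $G$ increases with $\nu$. The second formula thus gives $Q\ge-\frac1{n+2}\varphi$, and
\[
s\partial_s\ell=\frac{L\mu+Q*\sigma}\mu\ge L\ell-\frac1{n+2}.
\]
Altogether, $s\partial_sh=Lh+Q*\ell+\varphi*(s\partial_s\ell)\ge2Lh-\frac2{n-1}$.\smallskip

\noindent\textit{(iii)} For $0\le e\in L^1$ put $v[e]=(K_s*e/K_s*\sigma)^{1/2}$. By Cauchy--Schwarz and Fubini,
\begin{equation}\label{schur}
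\int\sigma\,(K_s*v[e])^2\lesssim\int(K_s*\sigma)\,v[e]^2\lesssim\int e.
\end{equation}
From \eqref{sigma}, \eqref{ker} and Cauchy--Schwarz we get
\begin{equation}\label{ellt}
|\nabla\partial_\Sigma^l\ell|+\sqrt s\,|\partial_t\partial_\Sigma^l\ell|\lesssim\frac{K_s*(\sqrt\sigma D)}{K_s*\sigma}\le v[D^2].
\end{equation}
Putting the remaining $x$-derivatives on the outer kernel, we obtain the claims on $V_s=K_s*v[D^2]$.

Now let $\sigma_s=e^{s\Delta/2}\sigma$ and $e_s=|\nabla^2\sigma_s|^2/\sigma_s+|\nabla\sigma_s|^4/\sigma_s^3$. We can write $\varphi=\tilde\varphi*G_{s\Id/2}$, where
\[
0\le\tilde\varphi=n\int_1^\infty G_{s(\nu\Sigma-\Id/2)}\,\nu^{-n-1}d\nu\lesssim K_s.
\]
Then $\mu=\tilde\varphi*\sigma_s$, and H\"older's inequality gives
\[
\mu|\Delta\ell|^2\lesssim\frac{|\Delta\mu|^2}\mu+\frac{|\nabla\mu|^4}{\mu^3}\lesssim K_s*e_s.
\]
Hence $s|\nabla\Delta h|=s|\nabla\varphi*\Delta\ell|\lesssim\tilde V_s:=\sqrt s\,K_s*v[e_s]$. By \eqref{schur}, it remains to prove that $\int_0^1\int e_s\,dx\,ds\lesssim\N^2$.

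Put $\lambda_s=\log\sigma_s$. Note that $\sigma_s\ge1$ and that $\sigma_s-1$ lies in every $H^k$, so we may integrate by parts:
\[
\int\sigma_s|\nabla\lambda_s|^4=-\int\sigma_s\di(|\nabla\lambda_s|^2\nabla\lambda_s)\lesssim\int\sigma_s|\nabla^2\lambda_s||\nabla\lambda_s|^2.
\]
Together with $\nabla^2\sigma_s=\sigma_s(\nabla^2\lambda_s+\nabla\lambda_s\otimes\nabla\lambda_s)$, this gives $\int e_s\lesssim\int\sigma_s|\nabla^2\lambda_s|^2$. Finally, the Fisher information satisfies the classical identity \cite{BE}
\[
\frac d{ds}\int\frac{|\nabla\sigma_s|^2}{\sigma_s}=-\int\sigma_s|\nabla^2\lambda_s|^2,
\]
and by convexity it is at most $\int|\nabla\sigma|^2/\sigma\lesssim\N^2$.\smallskip

\noindent\textit{(iv)} The left-hand side equals
\[
-2s\iint\theta(x)\,J(x)\cdot\nabla\varphi_{s,\Sigma(x)}(x-y)\,(\partial_t\ell)(s,\Sigma(x),t,y)\,dy\,dx.
\]
Replace $\theta(x),\Sigma(x)$ by $\theta(y),\Sigma(y)$. They change by $\lesssim\kappa|x-y|/\sqrt s$, and the factor $|x-y|$ is absorbed by \eqref{ker} with $k=1$. By \eqref{ellt}, the error is $\lesssim\kappa\int|J|V_s\lesssim\kappa\N^2$.

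After the replacement we integrate in $x$ first. Since $\varphi$ is even, \eqref{sigma} gives $\int J(x)\cdot\nabla\varphi(x-y)\,dx=(\partial_t\mu-\varphi*f)(y)$. With everything evaluated at $\Sigma=\Sigma(y)$, we are left with
\[
-2s\int\theta\,\frac{\partial_t\mu}\mu\,(\partial_t\mu-\varphi*f)\,dy\le\frac s2\int\frac{|\varphi*f|^2}\mu\,dy\lesssim s\int K_s*D^2\lesssim s\N^2.\qedhere
\]
\end{proof}

\subsection{The flow across scales}
For a positive definite symmetric matrix $Z$ with $\tr Z<1$, set
\[
z=1-\tr Z,\qquad W(Z)=\log\frac{\det Z}z,\qquad\Sigma(Z)=z\,\nabla W(Z)=\Id+zZ^{-1}.
\]
Let $\mathcal O$ be the open set of such matrices with $W(Z)>W(\eps\Id)-1$. On $\mathcal O$, the least eigenvalue of $Z$ is at least $\det Z\ge\eps^2z/3$. Hence
\begin{equation}\label{SZ}
\Sigma(Z)\in\mathcal S,\qquad|\partial_Z^k\Sigma(Z)|\lesssim z^{-k}\qquad(Z\in\mathcal O).
\end{equation}

From now on $s=e^{-\tau}$ and $\kappa=\tau^{-3/4}$, with $\tau\ge\tau_0$. The exponent is chosen so that $\kappa^2$ is integrable while $\tau\kappa\to\infty$. Let $\zeta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For each $(t,x)$ we solve the ordinary differential equation
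\begin{equation}\label{ode}
\partial_\tau Z=\kappa\,\theta\,H,\qquad Z(\tau_0)=\eps\Id,
\end{equation}
where
\[
H=-2s\nabla^2h,\qquad\theta=z\,\zeta(\kappa g),\qquad g=h-b\tau-2\tau_0,
\]
and $h,\nabla^2h$ are evaluated at $(s,\Sigma(Z),t,x)$.

\begin{lemma}\label{lem-ode}
If $\tau_0\ge C_\eps$, the solution of \eqref{ode} exists for all $\tau\ge\tau_0$, stays in $\mathcal O$, and satisfies
\begin{equation}\label{lyap}
W(Z(\tau))\ge W(\eps\Id)+\frac b2\int_{\tau_0}^\tau\kappa\,\zeta(\kappa g)\,d\tau'.
\end{equation}
Regarded as functions of $(\tau,t,x)$, the quantities $\theta$ and $\Sigma=\Sigma(Z)$ satisfy
\begin{gather}
\sqrt s\,(|\nabla\theta|+|\nabla\Sigma|)+s\,(|\nabla^2\theta|+|\nabla^2\Sigma|)\lesssim\kappa,\label{slowx}\\
\sqrt s\,\big\|\sqrt\sigma\,(|\partial_t\theta|+|\partial_t\Sigma|)\big\|_{L^2}\lesssim\kappa\N.\label{slowt}
\end{gather}
\end{lemma}

\begin{proof}
Primes denote total derivatives in $\tau$. As long as $Z\in\mathcal O$, Lemma \ref{lem-one}\textit{(i)} and \eqref{SZ} give $|Z'|\lesssim\kappa z$ and $|\Sigma'|\lesssim\kappa$. Hence $g'=-s\partial_sh-b+O(\kappa)$. By Lemma \ref{lem-one}\textit{(ii)}, for large $\tau_0$,
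\[
W(Z)'=\kappa\,\zeta(\kappa g)\,\Sigma:H\ge\kappa\,\zeta(\kappa g)\Big(g'+\frac b2\Big).
\]
Let $\Xi\ge0$ be the primitive of $\zeta$ that vanishes on $(-\infty,0]$. Since $\kappa'<0$ and $g\,\zeta(\kappa g)\ge0$, we have $\Xi(\kappa g)'\le\kappa\,\zeta(\kappa g)g'$. Also $g(\tau_0)\le0$, because $h\le\log(1+C_\eps e^{\tau_0})\le2\tau_0$ at $\tau=\tau_0$. Integration gives \eqref{lyap}.

Moreover $|(\log z)'|\lesssim\kappa$. Together with \eqref{lyap}, this keeps $Z$ in a compact subset of $\mathcal O$ on bounded $\tau$-intervals. So the solution is global.

Write \eqref{ode} as $Z'=\kappa\Psi(\tau,Z,t,x)$. By Lemma \ref{lem-one}\textit{(i)}, \textit{(iii)} and \eqref{SZ},
\[
|\nabla_x^k\partial_Z^l\Psi|\lesssim z^{1-l}s^{-k/2},\qquad|\partial_t\Psi|\lesssim zs^{-1/2}V_s.
\]
Differentiating the equation with respect to its parameters, we find
\begin{align*}
|\nabla Z'|&\lesssim\kappa\big(|\nabla Z|+zs^{-1/2}\big),\qquad|\partial_tZ'|\lesssim\kappa\big(|\partial_tZ|+zs^{-1/2}V_s\big),\\
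|\nabla^2Z'|&\lesssim\kappa\big(|\nabla^2Z|+z^{-1}|\nabla Z|^2+zs^{-1}\big).
\end{align*}
Set
\[
N_0=\frac{\sqrt s\,|\partial_tZ|}{\kappa z},\qquad N_1=\frac{\sqrt s\,|\nabla Z|}{\kappa z},\qquad N_2=\frac{s\,|\nabla^2Z|}{\kappa z}.
\]
These vanish at $\tau_0$. We have $s'=-s$ and $|(\log(\kappa z))'|\lesssim\kappa$. For large $\tau_0$ it follows that, a.e.\ in $\tau$,
\[
N_0'+\tfrac14N_0\lesssim V_s,\qquad N_1'+\tfrac14N_1\lesssim1,\qquad N_2'+\tfrac14N_2\lesssim1+N_1^2.
\]
Hence $N_1+N_2\lesssim1$, and $\|\sqrt\sigma N_0\|_{L^2}\lesssim\N$ by Minkowski's inequality. Now \eqref{slowx} and \eqref{slowt} follow from the chain rule, \eqref{SZ} and Lemma \ref{lem-one}. Here we use that every derivative of $\zeta(\kappa g)$ carries a factor $\kappa$.
\end{proof}

\subsection{The field}
In the next lemma $\Omega(t)$ is defined with $\delta=\eps$, and $|\cdot|$ denotes the operator norm on matrices.

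\begin{lemma}\label{lem-field}
There is $U_0\le C_\eps$ such that, for every $U_1>U_0$, there is a field $Y\in C^1(I;C_b^2)$ with the following properties.\smallskip

\noindent\textit{(i)} $|Y|\le1$, $|\nabla Y|\le2$, $\di Y\ge-4\eps$, and $\nabla Y\le\Id$ as quadratic forms.\smallskip

\noindent\textit{(ii)} $\di Y\ge1-5\eps$ on $\Omega(t)$.\smallskip

\noindent\textit{(iii)} $\|\sqrt\sigma\,\nabla\di Y\|_{L^2}\le\eps\N$.\smallskip

\noindent\textit{(iv)} $\int\psi\,\partial_tY\cdot J\,dx\le\eps\N^2$ whenever $0\le\psi\le1$ and $|\nabla\psi|\le1$.
\end{lemma}

\begin{proof}
We first fix $\tau_0$ large and then $U_0$, both independently of $U_1$ and $I$. Put $\tau_1=\max\{\tau_0,(p-1)\log U_1\}$ and
\[
Y(t,x)=-\int_{\tau_0}^{\tau_1}2s\,\kappa\,\theta(\tau,t,x)\,(\nabla h)(s,\Sigma(\tau,t,x),t,x)\,d\tau.
\]
The range of $\tau$ is bounded and $\sigma-1,J,f\in C(I;L^1)$. So $Y$ has the stated regularity, by \eqref{sigma} and the smooth dependence of \eqref{ode} on parameters. All the errors below are controlled by
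\[
\epsilon_0=\int_{\tau_0}^\infty(\kappa^2+\sqrt s)\,d\tau,
\]
which tends to $0$ as $\tau_0\to\infty$.\smallskip

\noindent\textit{(i)} By Lemma \ref{lem-one}\textit{(i)}, $|Y|\lesssim\epsilon_0$. Differentiate $Y$ in $x$. By \eqref{slowx}, the terms containing $\nabla\theta$ or $\nabla\Sigma$ are $\lesssim\kappa^2$. The remaining term is $\kappa\theta H=Z'$. Thus, for large $\tau_0$,
\begin{equation}\label{DY}
|\nabla Y-(Z(\tau_1)-\eps\Id)|\le C_\eps\epsilon_0\le\eps.
\end{equation}
Since $0<Z<\Id$, this proves \textit{(i)}.\smallskip

\noindent\textit{(iii)} Differentiate $Y$ twice. By \eqref{slowx} and Lemma \ref{lem-one}\textit{(iii)}, each term containing a derivative of $\theta$ or $\Sigma$ is $\lesssim\kappa^2V_s$. Hence
\[
|\nabla\di Y|\lesssim\int_{\tau_0}^{\tau_1}\big(\kappa\tilde V_s+\kappa^2V_s\big)\,d\tau.
\]
We apply Cauchy--Schwarz in $\tau$ to the first term and Minkowski's inequality to the second. This gives $\|\sqrt\sigma\,\nabla\di Y\|_{L^2}\lesssim(\sqrt{\epsilon_0}+\epsilon_0)\N$.\smallskip

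\noindent\textit{(iv)} Fix $\tau$. By \eqref{slowt}, \eqref{sigma} and Lemma \ref{lem-one}\textit{(i)}, the terms containing $\partial_t\theta$ or $\partial_t\Sigma$ contribute $\lesssim\kappa^2\N^2$. To the remaining term we apply Lemma \ref{lem-one}\textit{(iv)} with $\psi\theta$ in place of $\theta$; this is allowed by \eqref{slowx} and $\sqrt s\le\kappa$. That term contributes $\lesssim\kappa(\kappa+s)\N^2$. Integrating in $\tau$, we get the upper bound $C_\eps\epsilon_0\N^2$. We now fix $\tau_0$ so large that \textit{(i)}, \textit{(iii)} and \textit{(iv)} hold.\smallskip

\noindent\textit{(ii)} Let $x\in\Omega(t)$, $U=|w(x)|$ and $\Lambda=\log U$. If $U_0$ is large, the interval $[(p-2)\Lambda,(p-1)\Lambda]$ lies in $[\tau_0,\tau_1]$. For $\tau$ in this interval, $s\ge U^{1-p}\ge r(x)^2$. So, for every $\Sigma\in\mathcal S$,
\[
\mu(x)\gtrsim\frac1s\int_{B(x,r(x))}|w|^2\ge\frac{\eps^2U^{3-p}}{2s}\ge\frac{\eps^2}2U.
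\]
By Lemma \ref{lem-one}\textit{(i)}, $h\ge\Lambda-C_\eps$. Since $b\tau\le\Lambda/2$, for large $U_0$ we get $g\ge\Lambda/4$ and $\kappa g\ge1$ on the whole interval. Then \eqref{lyap} yields
\[
W(Z(\tau_1))\ge W(\eps\Id)+\frac b2(p-1)^{-3/4}\Lambda^{1/4}.
\]
As $z\le e^{-W}$, we have $\tr Z(\tau_1)\ge1-\eps$ once $U_0$ is large. We conclude by \eqref{DY}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-high}]
Take $\delta=\eps$, then $U_0$ from Lemma \ref{lem-field}, then $U_1$ from Lemma \ref{lem-conc}. For $R\ge2$ let
\[
\psi=1-\chi_R,\qquad X=\chi_R\,x+\psi Y.
\]
On the support of $\psi$ we have $w=u$ and $J=j$. The first claim follows from $|Y|\le1$.

For $|x|\le R$ we have $X=x$. Elsewhere,
\[
\nabla X=\chi_R\Id+\psi\nabla Y+(x-Y)\otimes\nabla\chi_R,
\]
and the last term has rank at most one and norm at most $2\eps$. Hence $\mathcal R_1\le C\eps\N^2$. Moreover $2-\di X\le1+7\eps$ on $\Omega(t)$, and $2-\di X\le4$ everywhere. By Lemma \ref{lem-conc},
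\[
\mathcal R_2\le c_p\int_{|x|>R}|u|^{p+1}+C\eps\N^2+C_\eps\int_{|x|>R}|u|^2.
\]
Next, $|\nabla\di X-\psi\nabla\di Y|\le C_\eps/R$. So Lemma \ref{lem-field}\textit{(iii)} gives $\mathcal R_3\le(C\eps+C_\eps/R)\N^2$. Finally, $\mathcal R_4\le\eps\N^2$ by Lemma \ref{lem-field}\textit{(iv)}. For large $R$ the second claim follows from Lemma \ref{lem-vir}.
\end{proof}

\section{Blow-up}\label{sec-blow}

We use the following consequence of comparison with the Riccati equation. If $\M$ is continuous on $I$ and $D^+\M\le C_1-c_1\M^2$, then
\begin{equation}\label{ric}
|\M(t)|\le C(c_1,C_1)\qquad\text{whenever }[t-1,t+1]\subset I.
\end{equation}
Indeed, where $\M^2>2C_1/c_1$ the function $\M$ decreases and $1/\M$ increases at rate at least $c_1/2$. A very negative value therefore cannot be continued forward for a unit of time, and a very positive value cannot be continued backward.

\begin{proof}[Proof of Theorem \ref{thm-av}]
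Let $t\ge1$ and $I=[t-1,t+2]$. If $p\le5$, use Proposition \ref{prop-low} and \eqref{coer3}. If $p>5$, use Proposition \ref{prop-high} and \eqref{coer5}. Fixing $\eps$ small, and then $R$ in the second case, we obtain
\[
|\M_X|\le C\N,\qquad D^+\M_X\le C-c\N^2\qquad\text{on }I,
\]
with constants independent of $t$. By \eqref{ric}, $|\M_X|\le C$ on $[t,t+1]$. Integrating the second inequality over this interval proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crit}]
By the symmetry $u(t)\mapsto\overline{u(-t)}$, it is enough to treat positive times. Suppose that $T_{\max}=\infty$. In this proof constants may depend on $u$, but not on $T$ or $R$. The hypothesis and \eqref{coer3} give $P(u(t))\le-c\N^2$ for all $t\ge0$.

Let $p\le5$. Proposition \ref{prop-low}, with $\eps$ small and $I=[0,T]$, gives $|\M_X|\le C\N$ and $D^+\M_X\le-c\N^2\le-c$. By \eqref{ric}, $c(T-2)\le\M_X(1)-\M_X(T-1)\le C$. This is false for large $T$.

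Let $p>5$, and put $m_R(t)=\int_{|x|>R}|u|^2$. We claim that
\[
4P(u)+c_p\int_{|x|>R}|u|^{p+1}\le-c\N^2+Cm_R^{1/2}.
\]
When $\N$ exceeds a suitable constant, this follows from \eqref{coer5}. Otherwise, the integral is at most $m_R^{1/2}\|u\|_{L^{2p}}^p\le Cm_R^{1/2}$, and we use $P\le-c\N^2$. For a fixed small $\eps$, Proposition \ref{prop-high} on $I=[0,T]$ therefore gives
\[
D^+\M_X\le-2c_0+Cm_R^{1/2},\qquad c_0>0.
\]

We finish in the manner of \cite{DWZ}, with Theorem \ref{thm-av} in place of the uniform bound assumed there. That theorem gives $\int_0^T\N\le CT$ for $T\ge1$. By \eqref{cont} with a cut-off at scale $R$,
\[
m_R(t)\le m_{R/2}(0)+CT/R,\qquad0\le t\le T.
\]
Take $R=AT$, with $A$ a large constant. For all large $T$ we then have $D^+\M_X\le-c_0$ on $[0,T)$.

Let $a_R$ be the radial function with $a_R(0)=0$ and $\nabla a_R=\chi_Rx$. It satisfies $0\le a_R\le C\min\{|x|^2,R^2\}$. By \eqref{cont} and the first estimate of Proposition \ref{prop-high},
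\[
0\le\int a_R\rho(T)\le\int a_R\rho(0)+T\int\chi_R\,x\cdot j(0)+CT-\frac{c_0}2T^2.
\]
By dominated convergence, $\int a_R\rho(0)=o(R^2)$ and $\int\chi_R\,x\cdot j(0)=o(R)$ as $R\to\infty$. The right-hand side is thus $-\frac{c_0}2T^2+o(T^2)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-data}]
\textit{(i)} We may assume that $u_0\ne0$. Put
\[
P_0=\min\{2E,0\},\qquad d=2S_\omega(v_\omega)-2\max\{E,0\}-\omega M>0.
\]
By Lemma \ref{lem-var} and the conservation laws, $P(u(t))\le P_0$ implies $P(u(t))\le P_0-d$. The continuous function $P(u(t))$ therefore avoids the interval $(P_0-d,P_0]$. If $P(u_0)<P_0$, then $P(u(t))\le-d$ on the whole lifespan, and Theorem \ref{thm-crit} applies in both directions. Otherwise $P(u(t))>P_0$ on the whole lifespan. Then $\N$ is bounded by \eqref{coer3}, and the solution is global.

\textit{(ii)} By \eqref{PE} and \eqref{charge} with $\beta=\frac2{p-3}$,
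\[
P(u(t))\le(p-1)E+\frac{p-3}2\,e^{\frac2{p-3}}|e_\alpha|M<0.
\]
Theorem \ref{thm-crit} applies again.
\end{proof}

\begin{remark}
We close with two comments on the scope of the results.\smallskip

\noindent\textup{(i)} For $\alpha\in\R$, negative energy alone does not force blow-up. Small nonzero multiples of the eigenfunction of $\Delta_\alpha$ have $E<0$ and $P>2E$, so they generate global solutions by Theorem \ref{thm-data}\textit{(i)}. We do not claim that the constant in Theorem \ref{thm-data}\textit{(ii)} is optimal.\smallskip

\noindent\textup{(ii)} The mass-critical power $p=3$ is not covered. In that case $P=2E+|q|^2/4\pi$, and \eqref{coer3} is no longer available.
\end{remark}

\end{document}
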